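\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{example}[theorem]{\indent\sc Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\rk}{rk}

\title{Isolating weights and polynomial-size hitting sets\\
for read-once oblivious algebraic branching programs\\
of polylogarithmic length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
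We construct, over every field, explicit hitting sets of polynomial size for read-once oblivious
algebraic branching programs in known variable order whose length and individual degree are
polylogarithmic in the width. The same holds for ordered set-multilinear branching programs of
polylogarithmic degree. For multilinear programs of arbitrary length and of size $s$, we obtain
hitting sets of size $s^{O(\log s/\log\log s)}$, which improves the bound $s^{O(\log s)}$ of Forbes
and Shpilka. The proof rests on a family of weights that merges \emph{an unbounded number of
consecutive blocks} at polynomial cost.
\end{abstract}

\section{Introduction}
This article concerns deterministic black-box identity testing for read-once oblivious algebraic
branching programs. We solve the problem in polynomial time when the length and the individual
degree are polylogarithmic. For programs of any length and small individual degree, we lower the
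exponent in the known bound by an unbounded factor.

Let $\F$ be a field. A \emph{read-once oblivious algebraic branching program} (ROABP) of length $n$,
width $w$ and individual degree $d$ is an expression
\begin{equation}\label{roabp}
f(x_1,\ldots,x_n)=u^{\mathsf T}M_1(x_1)M_2(x_2)\cdots M_n(x_n)\,v,
\end{equation}
where $u,v\in\F^w$ and $M_i$ is a $w\times w$ matrix of polynomials of degree at most $d$ in $x_i$.
The order of the variables is known throughout this article. A \emph{hitting set} for a class of
polynomials is a set of points on which no nonzero member of the class vanishes identically.
Hitting sets of size $(nwd)^{O(1)}$ for \eqref{roabp} exist by a dimension count, and it is a
well-known problem to construct them. This is the algebraic counterpart of the construction of
optimal pseudorandom generators for space-bounded computation.

Raz and Shpilka \cite{RS} gave a polynomial-time identity test that has access to the matrices
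$M_i$. In 2013, Forbes and Shpilka \cite{FS} constructed hitting sets of size $(nwd)^{O(\log n)}$,
in parallel with Nisan's generator \cite{Ni}. After work of Forbes, Saptharishi and Shpilka
\cite{FSS}, the same size was reached for an unknown order by Agrawal, Gurjar, Korwar and Saxena
\cite{AGKS}, who introduced basis isolation. Better bounds followed for \emph{narrow} programs, in
characteristic zero or large characteristic. Gurjar, Korwar and Saxena \cite{GKS} obtained the size
$O(ndw^{\log n})$. Guo and Gurjar \cite{GG} obtained a size polynomial in
$d\,(nw)^{\log n/\max\{1,\log\log n-\log\log w\}}$.

When $w\ge n$, all these bounds are $w^{\Omega(\log n)}$. They are superpolynomial even for
multilinear programs of length $(\log w)^2$. In the Boolean setting, by contrast, Nisan and
Zuckerman \cite{NZ} showed in the 1990s that programs of polylogarithmic length are fooled with a
seed of $O(\log w)$ bits (see also Armoni \cite{Ar}). Their argument uses the fact that a state of
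the program holds only $\log w$ bits. A state of \eqref{roabp} is a vector of $\F^w$, so that the
argument does not carry over.

We prove the algebraic analogue of their result for small individual degree, as a case of the
following theorem. All logarithms are in base $2$.

\begin{theorem}\label{main}
For $0<\varepsilon\le 1/2$, there is a constant $C$ with the following property. Let
$s\ge\max\{4,n,w\}$ and assume $\log d\le(\log s)^{1-\varepsilon}$. Then, over every field, there is
an explicit hitting set of size at most
$$s^{\,C\left(1+\frac{\log n}{\log\log s}\right)}$$
for ROABPs of length $n$, width $w$ and individual degree $d$. In particular, the size is
polynomial in $s$ if $n$ and $d$ are bounded by a fixed power of $\log s$.
\end{theorem}

Here \emph{explicit} means that the set is computed deterministically in a number of steps, field
operations included, that is polynomial in the stated bound. Over $\Q$ this also holds for bit
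operations. As usual, if $\F$ has fewer elements than the stated bound, the points are taken in an
extension field. The table compares the sizes for multilinear programs of width $w$, with $c>1$
fixed.
$$
\begin{array}{|c|c|c|c|}
\hline
\text{length } n & (\log w)^{c} & 2^{\sqrt{\log w}} & w^{c}\\
\hline
\text{earlier bounds} & w^{O(\log\log w)} & w^{O(\sqrt{\log w})} & w^{O(\log w)}\\
\hline
\text{Theorem \ref{main}} & w^{O(1)} & w^{O(\sqrt{\log w}/\log\log w)} & w^{O(\log w/\log\log w)}\\
\hline
\end{array}
$$
We do not reach polynomial size for all lengths. Nor do we improve the known bounds when $d$ is
polynomial in $s$, or when the order is unknown (see Remark \ref{limits}).

Our approach follows the scheme of basis isolation \cite{AGKS}. In each round, one passes to an
initial form of $f$ and merges neighbouring blocks of variables. In \cite{AGKS}, a round of
polynomial cost merges two blocks. We merge $(\log s)^{\Omega(1)}$ blocks with a single seed. The
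weights are scaled so that each block reacts to a digit of the seed more strongly than all the
blocks before it. The dependence of the earlier blocks on the same seed is then harmless, since
their orders are Lipschitz functions of the weights. This requires the blocks to have small degree,
which we maintain by an occasional substitution.

The closest related result concerns isolation of paths in directed graphs. Improving on van
Melkebeek and Prakriya \cite{MP}, Hoza recently obtained a polynomial-size isolating family and
proved $\mathsf{NL}=\mathsf{UL}$. We know of this work through the note of Pavan and Vinodchandran
\cite{PV}, who extend it to $\mathsf{LogCFL}$, and we claim no priority for the digit-by-digit
counting in Section 3. In the graph problem, the vertices or edges receive weights of their own. In
\eqref{roabp}, only the variables do, and different paths may cancel.

The article is arranged as follows. Section 2 contains the facts on initial forms that we need. In
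Section 3, we define the family of weights and bound the probability of a tie (see Proposition
\ref{tie}). In Section 4, we prove the isolation theorem for consecutive blocks (see Theorem
\ref{merge}), which is the main step. In Section 5, we give the substitution that keeps the degrees
small (see Proposition \ref{reduce}). Section 6 presents examples, among them set-multilinear
programs. In Section 7, we state and prove Theorem \ref{precise}, which contains Theorem
\ref{main}.

\section{Initial forms of coefficient spaces}
We fix a field $\F$ and put $\N=\{0,1,\ldots\}$. Let $X$ be a finite set of variables. For
$e\in\N^X$, we write $x^e$ for the corresponding monomial and $|e|$ for its total degree. If
$Y\subseteq X$, we regard $\N^Y$ as a subset of $\N^X$.

A \emph{weight} is a vector $\omega\in\N^X$, and we put $\omega(e)=\sum_j\omega_je_j$. For a nonzero
polynomial $g$, let $\ord_\omega g$ be the least weight of a monomial of $g$, and let $\ini_\omega g$
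be the sum of the terms of that weight. We put $\ord_\omega 0=\infty$.

Let $V$ be a space of polynomials of finite dimension $k$. We denote by $\ini_\omega V$ the span of
the initial forms of its nonzero elements, and we put
$$V_\omega^{\ge t}=\{g\in V\mid \ord_\omega g\ge t\},\qquad
\lambda_a(V,\omega)=\max\{t\in\Z\mid \dim V_\omega^{\ge t}\ge a\}\quad(1\le a\le k).$$

\begin{lemma}\label{orders}
$(i)$ The order of every nonzero $g\in V$ is one of the numbers $\lambda_a(V,\omega)$.

$(ii)$ We have $\dim\ini_\omega V=k$.

$(iii)$ Let $\omega,\omega'$ be weights and $\eta\in\N$. Assume $|\omega(e)-\omega'(e)|\le\eta$ for
every monomial $x^e$ that occurs in an element of $V$. Then
$|\lambda_a(V,\omega)-\lambda_a(V,\omega')|\le\eta$ for $1\le a\le k$.
\end{lemma}
\begin{proof}
$(i)$ Put $t=\ord_\omega g$ and $a=\dim V_\omega^{\ge t}$. Since $g\notin V_\omega^{\ge t+1}$, we
have $\dim V_\omega^{\ge t+1}<a$. Hence $\lambda_a(V,\omega)=t$.

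$(ii)$ Taking the terms of weight $t$ identifies $V_\omega^{\ge t}/V_\omega^{\ge t+1}$ with the part
of weight $t$ of $\ini_\omega V$. We sum over $t$.

$(iii)$ We have $V_\omega^{\ge t}\subseteq V_{\omega'}^{\ge t-\eta}$ for all $t$, and the same
inclusion with $\omega$ and $\omega'$ exchanged.
\end{proof}

\begin{definition}
Let $f\in\F[X]$ be nonzero and $Y\subseteq X$. Write $f=\sum_\mu g_\mu\,\mu$, where $\mu$ runs over
the monomials in $X\setminus Y$ and $g_\mu\in\F[Y]$. The \emph{coefficient space} $V_Y(f)$ is the
span of the $g_\mu$, and $\rk_Yf$ is its dimension. A \emph{letter} of $f$ on $Y$ is an exponent
$e\in\N^Y$ such that $x^e$ occurs in some $g_\mu$. We say that $\omega$ \emph{isolates} a space $V$
if $\ini_\omega g$ is a single term for every nonzero $g\in V$.
\end{definition}

The last notion is the basis isolation of \cite{AGKS}, written in dual form. Note that
$V_\emptyset(f)=\F$ and $V_X(f)=\F f$.

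\begin{lemma}\label{initial}
Let $f\in\F[X]$ be nonzero, $Y\subseteq X$, and let $\omega$ be a weight.

$(i)$ We have $V_Y(\ini_\omega f)\subseteq\ini_\omega V_Y(f)$. In particular,
$\rk_Y(\ini_\omega f)\le\rk_Yf$.

$(ii)$ If $\omega$ isolates $V_Y(f)$, then $\ini_\omega f$ has at most $\rk_Yf$ letters on $Y$.
\end{lemma}
\begin{proof}
The polynomial $\ini_\omega f$ is the sum of $(\ini_\omega g_\mu)\,\mu$ over those $\mu$ for which
$\ord_\omega(g_\mu\mu)$ is least. With Lemma \ref{orders} $(ii)$, this gives item $(i)$. Under the
assumption of item $(ii)$, the space $\ini_\omega V_Y(f)$ is spanned by $\rk_Yf$ monomials, so that
item $(ii)$ follows from item $(i)$.
\end{proof}

The next standard fact carries a hitting set for an initial form back to the polynomial itself.

\begin{lemma}\label{lift}
Let $p\in\F^X$ satisfy $(\ini_\omega f)(p)\ne0$, and let $S\subseteq\F$ have more than
$\deg f\cdot\max_j\omega_j$ elements. Then $f\big((\theta^{\omega_j}p_j)_j\big)\ne0$ for some
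$\theta\in S$.
\end{lemma}
\begin{proof}
The polynomial $f\big((t^{\omega_j}p_j)_j\big)\in\F[t]$ has degree at most
$\deg f\cdot\max_j\omega_j$, and one of its coefficients is $(\ini_\omega f)(p)$.
\end{proof}

\section{Weights with random digits}
In this section, $X=\{x_1,\ldots,x_N\}$. Let $Q\ge5$ be a prime and $T$ a positive integer. The
prime $Q$ is unrelated to the characteristic of $\F$. We put
$$B=Q^4,\qquad \mathcal D=\{0,1,\ldots,Q-1\},$$
and we fix a basis of $\F_{Q^T}$ over $\F_Q$.

\begin{definition}\label{hash}
A \emph{seed} is a triple $(\alpha,\beta,\rho)\in\F_{Q^T}\times\F_{Q^T}\times\mathcal D^T$. Let
$c_{1,j},\ldots,c_{T,j}\in\mathcal D$ be the integers that represent the coordinates of
$\beta\alpha^j$. For $e\in\Z^N$, we define the integers
$$c_\tau(e)=\sum_{j=1}^Nc_{\tau,j}e_j\quad(1\le\tau\le T),\qquad
h_\rho(e)=\sum_{\tau=1}^TB^{\tau-1}\rho_\tau\,c_\tau(e).$$
For distinct $\rho,\rho'\in\mathcal D^T$, we put $\|\rho-\rho'\|=B^{\tau-1}$, where $\tau$ is the
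largest index with $\rho_\tau\ne\rho'_\tau$.
\end{definition}

The use of $\beta\alpha^j$ is the powering construction of Alon, Goldreich, H{\aa}stad and Peralta
\cite{AGHP}. We omit $\alpha$ and $\beta$ from the notation.

\begin{lemma}\label{digits}
Fix $\alpha,\beta$. Let $e,e'\in\N^N$ with $|e|,|e'|<Q$. Let $\rho\ne\rho'$, and let $\tau$ be the
largest index at which they differ.

$(i)$ We have $|h_\rho(e)-h_{\rho'}(e)|\le Q^3\|\rho-\rho'\|$.

$(ii)$ If $c_\tau(e-e')\ne0$, then
$|h_\rho(e-e')-h_{\rho'}(e-e')|\ge(1-1/Q)\|\rho-\rho'\|$.
\end{lemma}
\begin{proof}
For every $\sigma$, the integers $c_\sigma(e)$ and $c_\sigma(e')$ lie in $[0,(Q-1)^2]$. Thus
$|c_\sigma(e-e')|\le(Q-1)^2$. Moreover $|\rho_\sigma-\rho'_\sigma|\le Q-1$ and
$(Q-1)^3/(B-1)\le1/Q$. The left side of item $(i)$ is therefore at most
$$(Q-1)^3\sum_{\sigma\le\tau}B^{\sigma-1}\le\frac{B^\tau}{Q}=Q^3B^{\tau-1}.$$
In item $(ii)$, the term of index $\tau$ is a nonzero multiple of $B^{\tau-1}$, and the terms of
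smaller index contribute at most $B^{\tau-1}/Q$ in absolute value.
\end{proof}

The point of the next proposition is that the target $\psi$ may depend on the whole seed.

\begin{proposition}\label{tie}
Let $e,e'\in\N^N$ be distinct, with $|e|,|e'|<Q$. Let $\psi$ be a real function of the seed such
that
\begin{equation}\label{lipschitz}
|\psi(\alpha,\beta,\rho)-\psi(\alpha,\beta,\rho')|\le\tfrac12\|\rho-\rho'\|
\quad\text{for all }\alpha,\beta\text{ and }\rho\ne\rho'.
\end{equation}
Then, for a uniformly random seed,
$$\Pr\big[h_\rho(e-e')=\psi(\alpha,\beta,\rho)\big]\le(N+1)\,Q^{-T/2}.$$
\end{proposition}
\begin{proof}
Fix $\alpha,\beta$, and put $I=\{\tau\mid c_\tau(e-e')=0\}$. Suppose that two distinct vectors
$\rho,\rho'$ both satisfy the equation. Since $1-1/Q>1/2$, Lemma \ref{digits} $(ii)$ and
\eqref{lipschitz} show that the largest index at which they differ belongs to $I$. A solution is
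thus determined by its coordinates in $I$. Hence the conditional probability is at most
$Q^{|I|-T}$.

The entries of $e-e'$ are less than $Q$ in absolute value and not all zero. So the polynomial
$P(t)=\sum_j(e_j-e'_j)t^j$ is nonzero modulo $Q$, and $P(\alpha)=0$ has probability at most
$NQ^{-T}$. Assume $P(\alpha)\ne0$. Then $\beta P(\alpha)$ is uniform in $\F_{Q^T}$, and its
coordinates are the residues of the $c_\tau(e-e')$ modulo $Q$. The number $|I|$ is at most the
number of zero coordinates. The mean of $Q^{|I|-T}$ over $\beta$ is therefore at most
$$\left(\frac1Q\cdot1+\Big(1-\frac1Q\Big)\cdot\frac1Q\right)^T\le\Big(\frac2Q\Big)^T\le Q^{-T/2}.$$
Adding the two contributions proves the proposition.
\end{proof}

\section{Isolation of monomials on consecutive blocks}
We keep the notation of Section 3. Let $X$ be partitioned into an ordered list of nonempty sets,
called \emph{blocks}. An \emph{interval} is a union of consecutive blocks. Given $r\ge1$, we cut the
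list, starting from the left, into runs of $r$ blocks, the last run being possibly shorter. The
union of a run is called a \emph{group}.

\begin{definition}\label{family}
To a seed we attach the weight $\omega$ defined by
$$\omega_j=B^{i-1}\sum_{\tau=1}^TB^{\tau-1}\rho_\tau c_{\tau,j}
\quad\text{if $x_j$ lies in the $i$th block of its group.}$$
We denote by $\Omega(Q,T,r)$ the family of these weights, indexed by the seeds.
\end{definition}

This family has $Q^{3T}$ members, whose entries are less than $Q^{4(r+T)}$. If $e$ is supported on
the $i$th block of a group, then $\omega(e)=B^{i-1}h_\rho(e)$.

\begin{theorem}\label{merge}
Let $f\in\F[X]$ be nonzero, and let $K\ge\max\{2,|X|\}$. Assume that

$(a)$ on each block, $f$ has at most $K$ letters, all of total degree less than $Q$;

$(b)$ $\rk_Yf\le K$ for every interval $Y$.

\noindent
If $Q^T\ge K^{16}$, then at least half of the weights $\omega\in\Omega(Q,T,r)$ isolate $V_Y(f)$ for
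all groups $Y$ at once. For such a weight, $\ini_\omega f$ has at most $\rk_Yf$ letters on each
group $Y$.
\end{theorem}
\begin{proof}
Consider a group with blocks $Y_1,Y_2,\ldots$. Let $\Sigma_i$ be the set of letters of $f$ on $Y_i$.
Put $V_i=V_{Y_1\cup\cdots\cup Y_i}(f)$ and $V_0=\F$. These objects do not depend on the seed. By the
definition of the coefficient spaces,
\begin{equation}\label{nested}
V_i\subseteq\bigoplus_{e\in\Sigma_i}V_{i-1}\,x^e.
\end{equation}
By a \emph{tie}, we mean an equality
\begin{equation}\label{eqtie}
\lambda_a(V_{i-1},\omega)+\omega(e)=\lambda_{a'}(V_{i-1},\omega)+\omega(e'),
\end{equation}
where $e,e'\in\Sigma_i$ are distinct and $1\le a,a'\le\dim V_{i-1}$.

We first bound the probability of \eqref{eqtie} for fixed $i,a,a',e,e'$. This equality reads
$h_\rho(e-e')=\psi(\alpha,\beta,\rho)$, with
$$\psi(\alpha,\beta,\rho)=B^{1-i}\big(\lambda_{a'}(V_{i-1},\omega)-\lambda_a(V_{i-1},\omega)\big).$$
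The exponent of a monomial that occurs in $V_{i-1}$ is a sum of one letter from each of
$\Sigma_1,\ldots,\Sigma_{i-1}$. By Lemma \ref{digits} $(i)$, replacing $\rho$ with $\rho'$ changes
the weight of such a monomial by at most
$$\sum_{l=1}^{i-1}B^{l-1}Q^3\|\rho-\rho'\|\le\frac{Q^3}{B-1}\,B^{i-1}\|\rho-\rho'\|.$$
By Lemma \ref{orders} $(iii)$, the same bound holds for the change of each
$\lambda_a(V_{i-1},\omega)$. As $2Q^3/(Q^4-1)<1/2$ for $Q\ge5$, the function $\psi$ satisfies
\eqref{lipschitz}. Proposition \ref{tie} shows that \eqref{eqtie} has probability at most
$2K\cdot K^{-8}$.

Over all groups, there are at most $K$ blocks, and each block gives at most $K^4$ choices of
$(a,a',e,e')$. The probability that some tie occurs is thus at most $2K^{-2}\le1/2$.

Assume now that there is no tie. We show by induction on $i$ that $\omega$ isolates $V_i$. This is
clear for $i=0$. Let $g\in V_i$ be nonzero, and write $g=\sum_eg_ex^e$ with $g_e\in V_{i-1}$, as in
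\eqref{nested}. By Lemma \ref{orders} $(i)$ and the absence of ties, the nonzero summands $g_ex^e$
have pairwise distinct orders. Hence $\ini_\omega g=(\ini_\omega g_e)\,x^e$ for one letter $e$, and
this is a single term by the induction hypothesis. The last assertion follows from Lemma
\ref{initial} $(ii)$.
\end{proof}

The size of the family does not depend on $r$. Its entries remain polynomial in $K$ as long as
$r\log Q=O(\log K)$ and $T$ is chosen minimal.

\section{A substitution that lowers the degree}
As the blocks grow, so does the total degree of their letters, and Theorem \ref{merge} loses its
advantage. We now replace a long block that has few letters by a short block of nearly the same
individual degree. We start with a known fact on shifts of sparse polynomials (see
\cite{ASS,FSS}). It was combined with basis isolation by Gurjar, Korwar, Saxena and Thierauf
\cite{GKST}.

\begin{lemma}\label{sparse}
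Let $g$ be a nonzero polynomial with at most $2^\ell$ monomials. There is a set of at most $\ell$
variables such that $g$ remains nonzero when all the other variables are set to $1$.
\end{lemma}
\begin{proof}
Start with the set of all monomials of $g$. As long as it has two or more members, select a variable
whose exponent is not constant on it, and keep the members in which this exponent takes a least
frequent value. Each step leaves a nonempty set of at most half the size. After at most $\ell$ steps
one monomial is left, and no other monomial of $g$ has the same exponents in the selected variables.
Its term cannot cancel when the other variables are set to $1$.
\end{proof}

The substitution is a multiplicative form of the generator of Shpilka and Volkovich \cite{SV}, with
indices written in binary.

\begin{definition}\label{substitution}
Let $\ell,\nu\ge1$, and assume that every block has at most $2^\nu$ variables. Name the variables of
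a block $y_\gamma$, with distinct indices $\gamma\in\{0,1\}^\nu$. For this block we introduce $\ell$
\emph{sub-blocks} of new variables
$$\{z_i,u_{i,1},\ldots,u_{i,\nu}\}\qquad(1\le i\le\ell),$$
and we put
$$\Phi(y_\gamma)=\prod_{i=1}^{\ell}
\Big(1+z_i\prod_{b:\,\gamma_b=1}u_{i,b}\prod_{b:\,\gamma_b=0}(1-u_{i,b})\Big).$$
We do this for every block, with disjoint sets of new variables, and extend $\Phi$ to a homomorphism
of $\F$-algebras. The sub-blocks are ordered first by their block and then by $i$. For an interval
$Y$, we denote by $Y'$ the union of the sub-blocks of its blocks. Finally, $\zeta$ is the weight
equal to $1$ on the variables $z_i$ and to $0$ on the variables $u_{i,b}$.
\end{definition}

\begin{proposition}\label{reduce}
Let $f\ne0$ have individual degree at most $\delta$, and let $1\le R\le2^\ell$. Assume that $f$ has
at most $R$ letters on each block, and that $\rk_Yf\le R$ for every interval $Y$. Then
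$\Phi(f)\ne0$, and $\tilde f=\ini_\zeta\Phi(f)$ has the following properties.

$(i)$ The individual degree of $\tilde f$ is at most $\ell\delta$.

$(ii)$ We have $\rk_{Y'}\tilde f\le R$ for every interval $Y$.

$(iii)$ We have $\rk_Z\tilde f\le R^3$ for every union $Z$ of consecutive sub-blocks.
\end{proposition}
\begin{proof}
For a block $Y$, let $W_Y$ be the span of the monomials whose exponents are the letters of $f$ on
$Y$. Let $g\in W_Y$ be nonzero, and let $y_{\gamma^{(1)}},\ldots,y_{\gamma^{(m)}}$, with $m\le\ell$,
be the variables given by Lemma \ref{sparse}. In $\Phi(g)$, we set
$(u_{i,1},\ldots,u_{i,\nu})=\gamma^{(i)}$ for $i\le m$, and $z_i=0$ for $i>m$. The result is $g$
evaluated at $y_{\gamma^{(i)}}=1+z_i$, with the other variables equal to $1$. It is a nonzero
polynomial of total degree at most $\ell\delta$. Consequently,
\begin{equation}\label{loworder}
\Phi(g)\ne0\quad\text{and}\quad\ord_\zeta\Phi(g)\le\ell\delta
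\qquad\text{for all nonzero }g\in W_Y.
\end{equation}
The polynomial $f$ belongs to the tensor product of the spaces $W_Y$ over all blocks. A tensor
product of injective linear maps is injective, so that $\Phi(f)\ne0$.

$(i)$ For a block $Y$, we have $V_{Y'}(\Phi(f))\subseteq\Phi(W_Y)$. By \eqref{loworder} and Lemma
\ref{initial} $(i)$, each letter of $\tilde f$ on $Y'$ has total degree at most $\ell\delta$ in the
variables $z_i$. In any monomial of $\Phi(f)$, the exponent of $u_{i,b}$ is at most that of $z_i$.
This proves item $(i)$.

$(ii)$ We have $V_{Y'}(\Phi(f))\subseteq\Phi(V_Y(f))$, and we apply Lemma \ref{initial} $(i)$.

$(iii)$ The image under $\Phi$ of a monomial of one block is a product of $\ell$ factors, one in the
variables of each sub-block. If $Z$ comes from a single block, then $V_Z(\Phi(f))$ lies in the span
of at most $R$ partial products, one for each letter. Otherwise, write $Z=Z_1\cup Y'\cup Z_2$, where
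$Z_1$ and $Z_2$ come from the first and the last block concerned, and $Y$ is the possibly empty
interval between them. Then $V_Z(\Phi(f))$ lies in the span of the products $g_1\Phi(g)g_2$, where
$g\in V_Y(f)$ and each of $g_1,g_2$ is one of at most $R$ partial products. This span has dimension
at most $R^3$, and we conclude by Lemma \ref{initial} $(i)$.
\end{proof}

\section{Examples}
For a nonzero $f\in\F[x_1,\ldots,x_n]$, we call \emph{interval rank} of $f$ the maximum of $\rk_Yf$
over the sets $Y=\{x_i,x_{i+1},\ldots,x_j\}$. Theorem \ref{precise} below depends on $f$ only through
$n$, the individual degree and the interval rank. We describe three cases to which it applies.

\begin{example}\label{exroabp}
Let $f$ be given by \eqref{roabp}, and let $Y=\{x_i,\ldots,x_j\}$. Every element of $V_Y(f)$ is a
linear combination of the entries of $M_i(x_i)\cdots M_j(x_j)$. Hence the interval rank of $f$ is at
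most $w^2$.
\end{example}

\begin{example}\label{exsml}
An ordered set-multilinear branching program, or tensor train, of degree $n$ and width $w$ computes
$$f=u^{\mathsf T}\Big(\sum_{a=1}^mA_{1,a}x_{1,a}\Big)\cdots\Big(\sum_{a=1}^mA_{n,a}x_{n,a}\Big)v,
\qquad A_{i,a}\in\F^{w\times w},\quad m\ge2.$$
Put $\mu=\lceil\log m\rceil$. For each $i$, replace $x_{i,1},\ldots,x_{i,m}$ by distinct multilinear
monomials in $\mu$ new variables. Distinct monomials of $f$ remain distinct, so that a nonzero $f$
becomes a nonzero multilinear polynomial in $n\mu$ variables. An interval of the new variables
consists of whole factors and of parts of at most two further factors. The interval rank is
therefore at most $w^22^{2\mu}\le4w^2m^2$.

We apply Theorem \ref{precise} $(i)$ with $s=4nw^2m^2$. Since $\log\mu\le\log\log s$, we obtain an
explicit hitting set of size $s^{O(1+\log n/\log\log s)}$. This is polynomial in $w$ and $m$
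whenever the degree $n$ is bounded by a fixed power of $\log(wm)$.
\end{example}

\begin{example}\label{exobdd}
Consider a directed graph with $n+1$ layers of at most $w$ vertices, whose edges go from each layer
to the next and carry labels $0$ or $1$. Let $\mathcal L\subseteq\{0,1\}^n$ be the set of words read
along the paths from a given vertex of the first layer to a given vertex of the last. Thus
$\mathcal L$ is accepted by a nondeterministic ordered binary decision diagram of width $w$.

The sum over these paths of the monomials $x^e$, where $e$ is the word read, has the form
\eqref{roabp} over $\Q$, and its set of exponents is $\mathcal L$. Let $n$ be bounded by a fixed
power of $\log w$. Theorem \ref{precise} $(ii)$ gives $w^{O(1)}$ explicit weights, with entries at
most $w^{O(1)}$, such that every nonempty $\mathcal L$ of this kind has a unique lightest word for
one of them. This derandomizes the isolation lemma of Mulmuley, Vazirani and Vazirani \cite{MVV} for
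these set systems, with weights polynomial in the size of the diagram.
\end{example}

\begin{remark}\label{limits}
Theorem \ref{merge} requires $Q$ to exceed the degree of the letters, and its weights grow like
$Q^{4r}$. If $d$ is polynomial in $s$, only a bounded number of blocks can be merged at polynomial
cost. Thus our method does not settle the problem of programs with $O(\log s)$ variables and
polynomial individual degree (see \cite{FGS} for log-variate models). The known order is needed in
Definition \ref{family}, where the weight of a variable depends on the position of its block.
\end{remark}

\section{Proof of Theorem \ref{main}}
We deduce Theorem \ref{main} from the following more general statement.

\begin{theorem}\label{precise}
For $0<\varepsilon\le1/2$, there is a constant $C$ with the following property. Let $n,d,s$ be
positive integers with $s\ge\max\{4,n\}$, and put
$$L=\log s,\qquad M=s^{\,C(1+\log n/\log L)}.$$
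Let $\mathcal P$ be the set of nonzero $f\in\F[x_1,\ldots,x_n]$ of individual degree at most $d$ and
interval rank at most $s$.

$(i)$ If $\log d\le L^{1-\varepsilon}$, then $\mathcal P$ has an explicit hitting set of size at
most $M$.

$(ii)$ If $\log(nd)\le L^{1-\varepsilon}$, then there is an explicit family of at most $M$ weights,
with entries at most $M$, such that for every $f\in\mathcal P$ some member $\omega$ makes
$\ini_\omega f$ a single term.
\end{theorem}

\begin{proof}[Proof of Theorem $\ref{main}$]
By Example \ref{exroabp}, it suffices to apply Theorem \ref{precise} $(i)$ with
$\lceil s\rceil^2$ in place of $s$.
\end{proof}

We turn to Theorem \ref{precise}. From now on, implied constants depend only on $\varepsilon$. If
$n=1$, or if $s$ is bounded in terms of $\varepsilon$, a grid of $(d+1)^n$ points and the weight
$\omega_j=(d+1)^{j-1}$ suffice. We may therefore assume that $n\ge2$ and that $L$ is large. Since
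ranks do not change under field extension, we may also assume $|\F|\ge M$.

\subsection{Choice of parameters}
We put
$$r=\lceil L^{\varepsilon/2}\rceil,\quad
J=\Big\lceil\frac{\log n}{\log r}\Big\rceil,\quad
b=\Big\lceil\frac{L^\varepsilon}{\log L}\Big\rceil,\quad
H=\Big\lfloor\frac{J-1}{b}\Big\rfloor,\quad
\nu=\lceil2L^\varepsilon\rceil.$$
Let $\ell=r^a$ be the least power of $r$ with $\ell\ge L$, and put $D=d\ell^H$. Let $Q$ be a prime
with $2^\nu D<Q\le2^{\nu+1}D$. Finally, put
$$K_1=s^3,\qquad K_2=s^3(D+1)^{\nu+1}.$$
For $i=1,2$, let $T_i$ be the least integer with $Q^{T_i}\ge K_i^{16}$.

\begin{lemma}\label{parameters}
Assume $\log d\le L^{1-\varepsilon}$. For large $L$, the following hold.

$(i)$ $J=O(1+\log n/\log L)$, \ $1\le a\le\lceil2/\varepsilon\rceil$, \ and \ $H\log L\le J$.

$(ii)$ $\ell(\nu+1)\le L^3$, \ $L^3r^b\le2^\nu$, \ and \ $5\le Q\le s$.

$(iii)$ $Q^{r+T_1}=2^{O(L)}$ \ and \ $Q^{1+T_2}=2^{O(L\log L)}$.
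\end{lemma}
\begin{proof}
We have $\frac\varepsilon2\log L\le\log r\le\frac12\log L$ and
$\log L\le b\le2L^\varepsilon/\log L$. This gives item $(i)$ and $r^b\le2^{L^\varepsilon}$. Since
$\ell\le rL\le L^2$, the first two assertions of item $(ii)$ follow.

Next, $J-1\le\log n/\log r\le2L/(\varepsilon\log L)$, so that
$H\le(2/\varepsilon)L^{1-\varepsilon}$. As $\varepsilon\le1/2$, we get
$$\log D\le\log Q=O(L^{1-\varepsilon}\log L).$$
Hence $Q\le s$, $r\log Q=O(L)$ and $\log K_2=O(L\log L)$. Item $(iii)$ follows from
$Q^{T_i}\le QK_i^{16}$.
\end{proof}

\subsection{Reduction to a single term}
We transform $f\in\mathcal P$ by a sequence of operations of two kinds. At the start, each variable
is a block.

A \emph{merging step} replaces the current polynomial by its initial form for a weight in
$\Omega(Q,T_1,r)$. The groups then become the new blocks.

A \emph{reduction} consists of three parts.
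\begin{enumerate}
\item[(R1)] Apply the substitution $\Phi$ with parameters $\ell,\nu$, and take the initial form for
$\zeta$. The sub-blocks become the blocks.
\item[(R2)] Take the initial form for a weight in $\Omega(Q,T_2,1)$.
\item[(R3)] Perform $a$ merging steps.
\end{enumerate}
Since $\ell=r^a$, the blocks at the end of a reduction are exactly the sets $Y'$, where $Y$ runs
over the blocks at its beginning.

The \emph{schedule} consists of $J$ merging steps, which we call main steps, with a reduction
inserted after the main steps of index $b,2b,\ldots,Hb$. The variables, the blocks and the families
of weights that occur in the schedule do not depend on $f$.

\begin{lemma}\label{schedule}
Assume $\log d\le L^{1-\varepsilon}$. For every $f\in\mathcal P$, the weights in the schedule can be
chosen so that the final polynomial is a single nonzero term, and every polynomial that occurs has
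total degree at most $s^3$.
\end{lemma}
\begin{proof}
We maintain the following conditions before and after each main step. Here $h$ is the number of
reductions completed, and $j\le b$ is the number of main steps since the last reduction, or since
the start if $h=0$.
\begin{enumerate}
\item[(A)] There are at most $n$ blocks and at most $nL^3\le s^2$ variables. Each block has at most
$L^3r^j\le2^\nu$ variables.
\item[(B)] The polynomial is nonzero, of individual degree at most $d\ell^h\le D$.
\item[(C)] It has at most $s$ letters on each block, and rank at most $s$ on each interval.
\end{enumerate}
They hold at the start, because $d+1\le s$.

Consider a main step. By (A) and (B), every letter has total degree at most $2^\nu D<Q$. Theorem
\ref{merge} thus applies with $K=K_1$, and we choose a weight that it provides. Passing to an
initial form increases neither degrees nor, by Lemma \ref{initial} $(i)$, ranks. The number of
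letters on a new block is at most the former rank on that set, hence at most $s$. So the conditions
are preserved.

Consider a reduction. Since $s\le2^\ell$, Proposition \ref{reduce} applies with $R=s$ and
$\delta=d\ell^h$. After (R1), the polynomial is nonzero and has individual degree at most
$d\ell^{h+1}\le D$. Its rank is at most $s^3$ on unions of consecutive sub-blocks, and at most $s$ on
$Y'$ for every former interval $Y$. These bounds persist through (R2) and (R3). Each former block
gives $\ell(\nu+1)\le L^3$ new variables. Hence there are at most $nL^3$ variables, and all letters
that occur during (R2) and (R3) have total degree at most $L^3D<Q$.

A sub-block has $\nu+1$ variables, and so carries at most $(D+1)^{\nu+1}$ letters. Theorem
\ref{merge}, with $K=K_2$ and groups of one block, gives a weight for (R2) that leaves at most $s^3$
letters on each sub-block. Theorem \ref{merge} with $K=K_1$ then applies to each step of (R3) in
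turn, and leaves at most $s^3$ letters on each new block. In the last of these steps, the groups are
the sets $Y'$ attached to the former blocks, on which the rank is at most $s$. At most $s$ letters
therefore remain on each of them. This restores (A), (B) and (C), with $h+1$ in place of $h$ and
with $j=0$.

Since $r^J\ge n$, the last main step has a single group, which consists of all the variables. The
rank on this set is $1$, so that the final polynomial is a single term.

For the last assertion, note that the individual degree of an image under $\Phi$ is at most the
largest total degree of a letter, which is less than $Q$. All the other polynomials have individual
degree at most $D<Q$. There are never more than $s^2$ variables, and $Q\le s$.
\end{proof}

\subsection{Proof of Theorem \ref{precise}}
\begin{proof}
$(i)$ We read the schedule backwards and build a set of points $\mathcal H$. We begin with the
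single point $(1,\ldots,1)$ in the last set of variables.

Suppose that an operation takes an initial form for a weight in a family $\Omega$ whose entries are
at most $W$. This includes the family $\{\zeta\}$, with $W=1$. We fix $S\subseteq\F$ with $s^3W+1$
elements and replace $\mathcal H$ by
$$\big\{(\theta^{\omega_j}p_j)_j\ \big|\ p\in\mathcal H,\ \omega\in\Omega,\ \theta\in S\big\}.$$
At a substitution $\Phi$, we replace each $p\in\mathcal H$ by the point whose coordinate at a
variable $y$ is $\Phi(y)(p)$. The resulting set does not depend on $f$.

Let $f\in\mathcal P$, and choose the weights as in Lemma \ref{schedule}. The final polynomial does
not vanish at $(1,\ldots,1)$. By Lemma \ref{lift} and backward induction, each polynomial of the
sequence is nonzero at some point of the corresponding set. In particular, this holds for $f$.

We now count. By Lemma \ref{parameters} $(iii)$, a merging step multiplies the size of $\mathcal H$
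by at most
$$Q^{3T_1}\big(s^3Q^{4(r+T_1)}+1\big)=2^{O(L)}.$$
Likewise, (R1) multiplies it by at most $2^{O(L)}$, and (R2) by at most $2^{O(L\log L)}$. There are
$J+aH$ merging steps and $H$ reductions. By Lemma \ref{parameters} $(i)$, the logarithm of the
product of all these factors is
$$O\big((J+aH)L+HL\log L\big)=O(JL)=O\Big(L\Big(1+\frac{\log n}{\log L}\Big)\Big).$$
For a suitable $C$, this product is at most $M$. It bounds $|\mathcal H|$, as well as the size of
every set $S$ that we used.

The prime $Q$ and the fields $\F_{Q^{T_i}}$ that are actually used can be found by exhaustive search
in time $M^{O(1)}$. The rest of the construction is a direct enumeration. Over $\Q$, we take for $S$
an initial segment of the positive integers. Each weight then adds at most $M^{O(1)}$ bits to a
coordinate, and each of the $H$ substitutions multiplies the bit length by $O(\ell\nu)=L^{O(1)}$.
Since $L^H\le2^J\le M$, the coordinates have $M^{O(1)}$ bits.

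$(ii)$ We keep $r$ and $J$, but take for $Q$ a prime with
$\max\{4,nd\}<Q\le2\max\{4,nd\}$, and define $T_1$ accordingly. We still have
$Q^{r+T_1}=2^{O(L)}$. Now every monomial of $f$ has total degree less than $Q$, so that no reduction
is needed. Applying Theorem \ref{merge} $J$ times gives weights $\omega^{(1)},\ldots,\omega^{(J)}$
whose successive initial forms turn $f$ into a single term. Put
$$A=1+nd\,Q^{4(r+T_1)},\qquad\omega=\sum_{i=1}^JA^{J-i}\omega^{(i)}.$$
On the monomials of $f$, each $\omega^{(i)}$ takes values in $\{0,\ldots,A-1\}$. Hence $\omega$
orders these monomials lexicographically by $(\omega^{(1)},\ldots,\omega^{(J)})$, and
$\ini_\omega f$ is the iterated initial form. The number of possible weights $\omega$ and their
entries are at most $2^{O(JL)}\le M$. This completes the proof of Theorem \ref{precise}.
\end{proof}

\end{document}
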